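\documentclass[10pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{A Quasi-Linear Solver for the Helmholtz Equation\\ in Randomly Perturbed Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study the discrete Helmholtz equation with an arbitrary wave speed that is perturbed at each grid point by independent noise, for instance by log-normal factors of any fixed variance. We assume no smoothness, no nontrapping condition and no absorption. In two and three dimensions we prove that, with high probability, a multilevel double sweep solves the system on $N$ grid points in $N(\log N)^{O(1)}$ arithmetic operations, setup included. The reason is that the transmission operator between two separated regions has numerical rank $O(k^{d-2+\varepsilon})$, against $k^{d-1}$ in a homogeneous medium. The same estimate bounds the GMRES iteration counts of the classical sweeping preconditioners on strips.
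\end{abstract}

\section{Introduction}

Sweeping methods aim to solve the heterogeneous Helmholtz equation at a cost close to the number of unknowns \cite{EYa,EYb,Stolk,CX,VG,LY}; see \cite{GZ} for a survey. Bouziani, Nataf and Tournier \cite{BNT} put several of these methods, and the earlier one of \cite{NN}, in a common algebraic form. They showed that convergence is governed by the operators describing reflection at the interfaces. In their cavity and Marmousi experiments, where reflections are strong, the iteration counts grow with the frequency or with the number of subdomains. The difficulty caused by reflections is also examined in \cite{PHL}. The wavenumber-explicit theory of \cite{GGGLS} covers smooth nontrapping media and a fixed decomposition.

For a rough medium without absorption, the best proved cost that we know of is still that of nested dissection \cite{George,LRT}. It is $O(N^{3/2})$ in two dimensions and $O(N^2)$ in three, or $O(N^{\mu/2})$ and $O(N^{2\mu/3})$ with a matrix multiplication algorithm of exponent $\mu$. For elliptic problems one does better because the Green's function has low rank between separated sets \cite{BH}. For waves this route has appeared closed. Engquist and Zhao \cite{EZ} proved that, already in a homogeneous medium, this rank is at least of order $k^{d-1}$, up to an arbitrarily small power of the wavenumber $k$.

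We show that the obstruction disappears when the coefficient is perturbed at random. This is a smoothed analysis in the sense of \cite{ST}, at a fixed noise level. The paper proves three results.
\begin{itemize}
\item The numerical rank between separated regions drops to $O(k^{d-2+\varepsilon})$, whatever the unperturbed medium (Theorem~\ref{th:rank}).
\item In dimensions two and three the system can be solved in quasi-linear time (Theorem~\ref{th:solver}). Closed cavities are included.
\item On a fixed number of overlapping strips, GMRES with any of the six preconditioners compared in \cite{BNT} needs $O(k^{d-2+\varepsilon})$ iterations (Theorem~\ref{th:gmres}). In two dimensions this is less than any power of $k$.
\end{itemize}

The exponent $d-2$ is that of Ohm's law. Mesoscopic physics predicts that a disordered cube of side $L$ transmits through at most about $L^{d-2}$ channels \cite{Bee}. Rigorous work on this subject includes \cite{BBD} on scaling limits of wires and \cite{QD} on diffusion at weak disorder. The work closest to our probabilistic estimate is the preprint \cite{OAI} on the planar Anderson model. We take from it the scattering energy \eqref{eq:energy}, its rank-one expansion, and the idea of placing artificial absorption in rare resonant cells. Our comparison argument is different and works in every dimension and over an arbitrary background. In exchange it needs a noise law of wide support, which \cite{OAI} does not. The coarse spaces of our solver are a nested variant of the local spectral spaces of \cite{BL,GenEO}, organized much as in recursive skeletonization \cite{MHDY}.

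The problem and the main results are stated in \S~\ref{sec:problem}. In \S~\ref{sec:shift} we analyze the equation with a small artificial absorption, and in \S~\ref{sec:rank} we deduce the rank estimate. The solver is defined and analyzed in \S~\ref{sec:solver}. Stripwise decompositions are treated in \S~\ref{sec:strips}.

\section{Statement of the problem and main results}\label{sec:problem}

Let $\Omega$ be a finite set of unknowns, called sites. Each site is attached to a point of the grid $\{1,\dots,n\}^d$, and $N:=n^d$. We consider
\begin{equation}\label{eq:system}
Au=f,\qquad A=H-\diag(v)-\ii\diag(\gamma).
\end{equation}
Here $H$ and $\gamma$ are deterministic and $v$ is real and random. We fix $C_0\ge2$ and a positive function $c_*$, and assume the following.
\begin{itemize}
\item[(A1)] Each grid point carries at most $C_0$ sites. The matrix $H$ is real symmetric, $|H_{xy}|\le C_0$ and $0\le\gamma_x\le C_0$. Write $x\sim y$ if $x\ne y$ and $H_{xy}\neq0$. In that case $|H_{xy}|\ge1/C_0$, and the grid points of $x$ and $y$ differ by at most one in each coordinate.
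\item[(A2)] The $v_x$ are independent, with $C^2$ densities on $\mathbb R$ satisfying
$|\rho_x|+|\rho_x'|+|\rho_x''|\le C_0(1+v^2)^{-3}$.
\item[(A3)] For every $M$, we have $\rho_x(v)\ge c_*(M)$ when $H_{xx}-1/C_0\le v\le M$.
\end{itemize}

The model example is the standard finite difference scheme for $(-\Delta-\omega^2/c^2)u=f$, multiplied by the square of the mesh size $h$. The domain may be any connected part of the grid, with Dirichlet, Neumann or impedance conditions and with or without absorbing layers. Then $v_x=(\omega h/c_x)^2$. Take
\[
c_x=c^0_x\,e^{\sigma g_x},
\]
where $\sigma>0$, the $g_x$ are independent standard Gaussians, and $c^0$ is \emph{any} wave speed for which $\omega h/c^0$ lies between two positive constants. Then (A1)--(A3) hold, all wave speeds are positive, and $n$ is proportional to the wavenumber $k$. Additive Gaussian noise on $v$ is also admissible.

Distances between sites are taken in the graph $\sim$, and $B_r(x)$ is the closed ball of radius $r$. We write $\one_X$ for the projection onto the sites of $X$, $\|u\|_X:=\|\one_Xu\|$, and $\|\cdot\|_F$ for the Frobenius norm. The number of singular values of $T$ greater than $\tau$ is denoted by $\rk_\tau T$. It is the least codimension of a subspace on which $\|Tg\|\le\tau\|g\|$, and it is at most $\|T\|_F^2/\tau^2$. Constants $C,c>0$ depend only on $d$, $C_0$, $c_*$ and on the exponents $\varepsilon,\theta$ when these occur. The theorems below are void for bounded $N$, so in their proofs we assume $N\ge C$.

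\begin{theorem}\label{th:rank}
Let $\varepsilon,\tau\in(0,1)$, $X\subset\Omega$ and $1\le L\le N$. Put $X^L:=\{y:\dist(y,X)\le L\}$ and $V:=|X^L\setminus X|$. With probability at least $1-CN^{-3}$, there is a subspace $Z\subset\mathbb C^\Omega$ of codimension at most
\begin{equation}\label{eq:r}
C\,V L^{-2+\varepsilon}\log^C(N/\tau)
\end{equation}
such that
\begin{equation}\label{eq:local}
\|u\|_X^2\le N^{12}\bigl(\|Au\|^2_{X^L}+\tau^2\|u\|^2\bigr)\qquad\text{for all }u\in Z.
\end{equation}
\end{theorem}

If $X$ is a cube of side $L$, then \eqref{eq:r} is $L^{d-2+\varepsilon}$ up to logarithms. Apply \eqref{eq:local} to $u=A^{-1}f$ with $f$ supported outside $X^L$. This shows that the corresponding block of $A^{-1}$ is within $N^6\tau\|A^{-1}\|$ of a matrix of that rank.

\begin{theorem}\label{th:solver}
Let $d\in\{2,3\}$. There is a deterministic algorithm, given only $A$ and the positions of the sites, with the following property. With probability at least $1-CN^{-2}$, it constructs in $CN\log^CN$ operations a linear operator $B$ which can be applied in $CN\log^CN$ operations and satisfies
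\[
\|I-BA\|\le 1/N .
\]
On this event, for every $f$ and every $\mathrm{TOL}\in(0,1)$, Richardson iteration solves \eqref{eq:system} to relative error $\mathrm{TOL}$ in $CN\log^CN\,\log(2/\mathrm{TOL})$ operations.
\end{theorem}

Operations are exact arithmetic operations, square roots and comparisons. In three dimensions the setup uses Strassen's multiplication. With classical dense linear algebra it costs $O(N^{1+\varepsilon})$ for every $\varepsilon>0$, and the cost of applying $B$ is unchanged.

\begin{remark}\label{rem:bounded}
For a given $\varepsilon$ the proof uses (A3) for a single value of $M$, which depends only on $d$, $C_0$ and $\varepsilon$. Theorem~\ref{th:solver} needs only $\varepsilon=1/20$. It therefore also holds for bounded positive coefficients whose range is wide enough, however small the density is on most of that range.
\end{remark}

\section{Analysis of the problem with a small absorption}\label{sec:shift}

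For a real function $\chi$ on $\Omega$, viewed also as a diagonal matrix, let $\|\nabla\chi\|^2:=\sum_{x\sim y}(\chi_x-\chi_y)^2$. This section proves the following estimate.

\begin{proposition}\label{pr:diff}
Let $\theta\in(0,1)$ and $G_\eta:=(A-\ii\eta)^{-1}$. For all $0<\eta\le1$ and all $\chi$,
\[
\E\,\bigl\|[\chi,\eta G_\eta]\bigr\|_F^2\le C\,\eta^{-\theta}\,\|\nabla\chi\|^2 .
\]
\end{proposition}

In a homogeneous medium the corresponding factor is $\eta^{-1}$. The proposition expresses that a wave of lifetime $1/\eta$ travels no further than about $\eta^{-1/2}$. The assumptions pass to principal submatrices of $A$, so the proposition applies to them with the same constant.

The idea is to put most of the artificial absorption inside sharp resonators that occur in the medium. Averaged over its tuning, a sharp resonator removes almost the same power from an incident wave whether it absorbs that power or scatters it. Reducing its absorption then has almost no effect on transport.

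\subsection{Preliminaries}

We write $\im T:=(T-T^*)/2\ii$. Let $\Gamma$ be a positive diagonal matrix and $G=(H-\diag(v)-\ii\Gamma)^{-1}$. Then $G=G^T$ and $\im G=G^*\Gamma G$. It follows that
\begin{equation}\label{eq:ward}
\sum_y\Gamma_y|G_{xy}|^2=\im G_{xx},\qquad \|\Gamma^{1/2}G\Gamma^{1/2}\|\le1,\qquad \|\Gamma^{1/2}G\|^2\le\|G\|\le 1/\min\Gamma .
\end{equation}
By the Schur complement formula, $G_{xx}=1/(\lambda_x-v_x)$, where $\lambda_x$ does not depend on $v_x$ and $\im\lambda_x<0$. Hence
\begin{equation}\label{eq:avg}
\int_{\mathbb R}\im G_{xx}\,dv_x=\pi .
\end{equation}
This gives a form of Wegner's estimate \cite{Weg}.

\begin{lemma}\label{le:wegner}
Let $T$ be a fixed $m\times m$ matrix with $\im T\le0$. Let $v_1,\dots,v_m$ be independent with densities at most $\bar\rho$. Then $\Pb\bigl(\|(T-\diag v)^{-1}\|\ge\Lambda\bigr)\le4\pi\bar\rho\, m/\Lambda$.
\end{lemma}

\begin{proof}
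Put $b=1/\Lambda$ and $R=(T-\diag v-\ii b)^{-1}$. Then $b\|R\|_F^2\le\tr\im R$. As in \eqref{eq:avg}, the right side has expectation at most $\pi\bar\rho m$. On the event considered, $\|R\|\ge1/(2b)$. Markov's inequality concludes.
\end{proof}

Given a site $y$ and $t\ge1$, we use a hat for quantities in which $v_y$ is replaced by $\ii t$. For a vector $j$ supported in a set $S$, the identity for $\im\hat G$ and its positivity give
\begin{equation}\label{eq:W}
t\,|(\hat Gj)_y|^2\le j^*(\im\hat G)j\le|S|\sum_{z\in S}|j_z|^2\im\hat G_{zz}.
\end{equation}

\subsection{One-site case}

Following \cite{OAI}, define the energy
\begin{equation}\label{eq:energy}
\mathcal E:=\bigl\|\Gamma^{1/2}[\chi,G]\Gamma^{1/2}\bigr\|_F^2=\sum_x\Gamma_xI_x,\qquad I_x:=\sum_y\Gamma_y(\chi_y-\chi_x)^2|G_{xy}|^2 .
\end{equation}
Let $D_x^t$ be the value of $I_x$ when $v_x$ is replaced by $\ii t$.

\begin{lemma}\label{le:onesite}
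Let $\rho(v)=t^{-1}\rho_1(v/t)$, where $t\ge1$ and $\rho_1$ satisfies a bound as in {\rm(A2)}. With all other variables fixed,
\[
\int\frac{\partial\mathcal E}{\partial\Gamma_x}\,\rho(v_x)\,dv_x\ge-C\,D_x^t .
\]
Moreover $D_x^t\le D_x^1$.
\end{lemma}

\begin{proof}
Subtracting a constant from $\chi$, assume $\chi_x=0$. Let $g$ be the inverse of the matrix with the site $x$ deleted, and let $a=-gH_{\cdot x}$. For $y,z\ne x$,
\[
G_{xy}=a_yG_{xx},\qquad G_{yz}=g_{yz}+a_ya_zG_{xx}.
\]
Put $m=\sum_y\Gamma_y\chi_y^2|a_y|^2$. Then $D_x^t=m/|\lambda_x-\ii t|^2$, which decreases with $t$. By \eqref{eq:ward},
\[
\mathcal E=2\sum_y\chi_y^2\Gamma_y\im G_{yy}-2\sum_{y,z}\chi_y\chi_z\Gamma_y\Gamma_z|G_{yz}|^2
=\mathcal E_0+\re(bG_{xx})-2q^2|G_{xx}|^2,
\]
where
\[
q=\sum_y\chi_y\Gamma_y|a_y|^2\in\mathbb R,\qquad
b=-2\ii\sum_y\chi_y^2\Gamma_ya_y^2-4\sum_{y,z}\chi_y\chi_z\Gamma_y\Gamma_za_ya_z\overline{g_{yz}} .
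\]
The numbers $\mathcal E_0,b,q$ depend on neither $v_x$ nor $\Gamma_x$. Applying \eqref{eq:ward} to $g$ gives $|b|\le6m$. Since $\partial G_{xx}/\partial\Gamma_x=\ii G_{xx}^2$,
\[
\frac{\partial\mathcal E}{\partial\Gamma_x}=\re(\ii bG_{xx}^2)+4q^2|G_{xx}|^2\im G_{xx}\ \ge\ \re\frac{\ii b}{(\lambda_x-v_x)^2}.
\]
It remains to prove $\bigl|\int\rho(v)(\lambda-v)^{-2}dv\bigr|\le C/(t^2+|\lambda|^2)$ for $\im\lambda<0$. By scaling we may take $t=1$. The part of the integral where $|\lambda-v|\ge1$ is bounded using $1+|\lambda|^2\le2(1+v^2)(1+|\lambda-v|^2)$. If $|\im\lambda|<1$, isolate the rest by a smooth cutoff supported in $|v-\re\lambda|\le2$ and integrate by parts twice. The resulting kernel $\log(\lambda-v)$ is uniformly integrable there, and (A2) gives the bound.
\end{proof}

\subsection{Resonators}

Let $M$ be large. Until the end of \S~\ref{sec:ode}, constants $C,c$ depend only on $d$ and $C_0$, whereas $C_M$ may also depend on $M$ and $c_*$.

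Fix a smooth probability density $\varphi$ supported in $[-1,1]$ with $\varphi(0)>0$. By (A3), for $p\in(0,M^{-2})$ small enough we can write
\[
\rho_x=p\rho_x^{\rm core}+p\rho^{\rm wall}+(1-2p)\rho_x^{\rm plain},
\]
where
\[
\rho_x^{\rm core}(v)=C_0\varphi\bigl(C_0(v-H_{xx})\bigr),\qquad \rho^{\rm wall}(v)=M^{-1}\varphi(v/M-2),
\]
and $\rho_x^{\rm plain}$ is a density satisfying (A2) with the constant $2C_0$. We sample $v$ accordingly. Each site first receives an independent \emph{type} (core, wall or plain), and then a value.

There is a \emph{resonator at $x$} if $x$ is a core, its neighbours are walls, and the sites of the \emph{collar} $B_2(x)\setminus B_1(x)$ are plain. Denote this event by $\mathcal R_x$, and the expectation conditional on it by $\E^x$. With $\alpha=M^{1/3}$ and $\beta=M^{2/3}$, define the weights
\[
\vartheta_y:=1+\alpha\frac{\one_{\mathcal R_y}}{\Pb(\mathcal R_y)}+\beta\sum_{x\sim y}\frac{\one_{\mathcal R_x}}{\Pb(\mathcal R_x)} .
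\]
The weight $\vartheta_y$ depends only on the types in $B_3(y)$, and $1\le\vartheta_y\le\bar\vartheta$ for a constant $\bar\vartheta=C_M$. For nonnegative random variables $Y_y$,
\begin{equation}\label{eq:weights}
\sum_y\E[\vartheta_yY_y]=\sum_x\Bigl(\E Y_x+\alpha\,\E^xY_x+\beta\sum_{y\sim x}\E^xY_y\Bigr).
\end{equation}
From now on
\[
\Gamma:=\diag(\gamma+\eta\vartheta),\qquad 0<\eta\le\eta_0:=M^{-5}\bar\vartheta^{-2}.
\]

We need two observations. The first is:
\begin{equation}\label{eq:switch}
\parbox{0.85\textwidth}{if the collar of $x$ is plain, then changing $B_1(x)$ from all plain to a resonator changes $\vartheta$ only on $B_1(x)$.}
\end{equation}
Indeed, suppose one of the two configurations has a resonator at $x'$ with $\dist(x,x')\le3$. The set $B_1(x')$ is connected, contains no plain site and meets $B_2(x)$. It therefore lies in $B_1(x)$, whose only possible core is $x$. So $x'=x$. Resonators further away are unaffected.

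For the second, let $u=GF$ with $F$ independent of $v_y$, and let $\hat u$ correspond to $v_y=\ii$. For every site $z$,
\begin{equation}\label{eq:M}
|\hat u_z|^2\le C\int|u_z|^2\rho(v_y)\,dv_y
\end{equation}
if $\rho$ is a core or plain density. For the wall density the same holds with $CM^2$ in place of $C$. To see this, write $u_z=P(v_y)/(\lambda_y-v_y)$ with $P$ affine, and use $|\lambda_y-v|^2\le(1+v^2)|\lambda_y-\ii|^2$. Core and plain densities are bounded and uniformly tight, so $\int|P|^2(1+v^2)^{-1}\rho\ge c|P(\ii)|^2$. For the wall density this integral is at least $cM^{-2}|P(\ii)|^2$.

The next lemma compares a field with and without a resonator. For $u=GF$, let $d_y^t$ be the value of $|u_y|^2$ when $v_y$ is replaced by $\ii t$.

\begin{lemma}\label{le:three}
Fix $x$ and write $B_r=B_r(x)$. Let $F$ be supported outside $B_5$ and depend only on the types outside $B_2$. Put $\Lambda=M^{1/6}$. If $M\ge C$, then
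\begin{align}
\E^xd_x^1&\le C\sum_{y\sim x}\E^x|u_y|^2,\label{eq:core}\\
\E^xd_y^M&\le CM^{-1}\,\E\|u\|_{B_5}^2\qquad(y\sim x),\label{eq:wall}\\
\E\, d_x^1&\le C\Lambda\,\E^x|u_x|^2+C\Lambda^{-1/4}\,\E\|u\|_{B_5}^2+CM^4\gamma_x\,\E|u_x|^2.\label{eq:plain}
\end{align}
\end{lemma}

\begin{proof}
When $v_x=\ii$, the diagonal entry of row $x$ has modulus at least one. The equation in that row gives $|\hat u_x|^2\le C\sum_{y\sim x}|\hat u_y|^2$, and \eqref{eq:core} follows from \eqref{eq:M}.

For the rest of the proof, condition on all types and values outside $B_2$. Let $S$ be the conditional expectation of $\|u\|^2_{B_5}$. With probability at least $1/2$, all sites of $B_2$ are plain and have values bounded by $C$. We may therefore fix one such configuration $v'$ whose field $u'$ satisfies $\|u'\|_{B_5}^2\le2S$.

\smallskip
\emph{Proof of \eqref{eq:wall}.} Consider a resonator at $x$, with $v_y$ replaced by $\ii M$. Let $U$ be $u'$ set to zero on $B_1$, and let $j=\hat G^{-1}U-F$. By \eqref{eq:switch}, $j$ is supported in $B_2$. Moreover $|j_z|^2\le CS$ on $B_1$, and $|j_z|^2\le C(1+v_z^2)S$ on the collar. Since $U_y=0$, we have $\hat u_y=-(\hat Gj)_y$. By \eqref{eq:W},
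\[
M\,d_y^M\le C\sum_{z\in B_2}|j_z|^2\im\hat G_{zz}.
\]
For $z=y$ use $\im\hat G_{yy}\le1$. For $z\neq y$, integrate over $v_z$ and use \eqref{eq:avg}. All three densities are bounded, and so is $(1+v^2)\rho_z^{\rm plain}$. Each term thus has expectation at most $CS$.

\smallskip
\emph{Proof of \eqref{eq:plain}.} If $\gamma_x>M^{-2}$, then \eqref{eq:M} gives $\E d_x^1\le CM^2\E|u_x|^2\le CM^4\gamma_x\E|u_x|^2$. So assume $\gamma_x\le M^{-2}$. Hats now refer to $v_x=\ii$. Let $g$ be the inverse of the matrix with $B_1$ deleted, and let $K$ be its principal block on the collar. We split the expectation into three cases.

\emph{Case 1: some site of $B_2$ is not plain.} This has probability at most $Cp$. Fix the types. The resolvent identity gives $\hat u=u'-\hat G(j+j')$, where
\[
j=\diag(v'-\hat v)u',\qquad j'=\ii\eta\diag(\vartheta'-\vartheta)u'
\]
are supported in $B_2$ and $B_5$ respectively. For each of the three densities, $(1+v^2)\rho(v)\le CM$. Hence \eqref{eq:W} and \eqref{eq:avg} bound the mean of $|(\hat Gj)_x|^2$ by $CMS$. The first inequality in \eqref{eq:W} also gives
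\[
|(\hat Gj')_x|^2\le\|\hat G\|\,\|j'\|^2\le2\eta\bar\vartheta^2S\le2S .
\]
This case contributes at most $CpMS\le CS/M$.

\emph{Case 2: $B_2$ is plain and $\|K\|>\Lambda$.} The matrix $K^{-1}$ is a Schur complement. As a function of the collar values it has the form $T-\diag v$ with $\im T\le0$. By Lemma~\ref{le:wegner}, this case has probability at most $C/\Lambda$. Now $j'=0$, so \eqref{eq:W} gives
\[
|\hat u_x-u'_x|^2\le|j^*\hat Gj|\le\|j\|\,\|\hat u-u'\|_{B_2}.
\]
With $\bar v=1+\max_{B_2}|v_z|$ we have $\|j\|\le C\bar vS^{1/2}$, and therefore
\[
d_x^1\le C\,\bar v\,S^{1/2}\bigl(\|\hat u\|_{B_2}+S^{1/2}\bigr).
\]
Given that $B_2$ is plain, $\bar v^4$ has bounded mean by (A2), and $\|\hat u\|^2_{B_2}$ has mean at most $CS$ by \eqref{eq:M}. By H\"older's inequality with exponents $4,4,2$, this case contributes at most $C\Lambda^{-1/4}S$.

\emph{Case 3: $B_2$ is plain and $\|K\|\le\Lambda$.} Fix also the collar values. Let $U=gF$, extended by zero to $B_1$, and let $J=\one_{B_1}HU$. Note that $J_x=0$. By \eqref{eq:switch}, $K$, $U$ and $J$ are the same whether $B_1$ is plain or a resonator. In the plain configuration $\hat u_x=-(\hat GJ)_x$. By \eqref{eq:W} and \eqref{eq:avg}, the mean of $d_x^1$ over the values in $B_1$ is at most $C\|J\|^2$. It therefore suffices to show that, for a resonator,
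\begin{equation}\label{eq:obs}
\text{the mean of $|u_x|^2$ over the values in $B_1$ is at least } c\|J\|^2/\Lambda .
\end{equation}

Eliminate all unknowns outside $B_1$. Since $x$ has no neighbour there, only the block $W$ on the walls changes. It becomes $W=-\diag(v)+O(\Lambda)$ with $v_y\in[M,3M]$. Hence
\[
W^{-1}=-\diag(1/v)+O(\Lambda M^{-2}).
\]
Let $h=(H_{yx})_{y\sim x}$. Eliminating the walls gives
\[
u_x=\frac{h^TW^{-1}J}{\lambda_x-v_x},\qquad \lambda_x=H_{xx}-\ii\Gamma_x-h^TW^{-1}h .
\]
Since $\Gamma_x\le2M^{-2}$, we have $|\lambda_x-H_{xx}|\le C/M$ and $|\im\lambda_x|\le C\Lambda M^{-2}$. The core density is bounded below near $H_{xx}$, so
\[
\int|\lambda_x-v|^{-2}\rho_x^{\rm core}(v)\,dv\ge c/|\im\lambda_x|\ge cM^2/\Lambda .
\]
The numerator of $u_x$ equals $-\sum_yh_yJ_y/v_y+O(\Lambda M^{-2}\|J\|)$. The variables $1/v_y$ are independent with variance $cM^{-2}$, and $|h_y|\ge1/C_0$. So the numerator has mean square at least $cM^{-2}\|J\|^2$ for large $M$. This proves \eqref{eq:obs}.
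\end{proof}

\subsection{Proof of Proposition~\ref{pr:diff}}\label{sec:ode}

Apply Lemma~\ref{le:three} to the point sources $F=\Gamma_y^{1/2}(\chi_y-\chi_x)\delta_y$ with $y\notin B_5(x)$, and sum over $y$. These sources are admissible because $\Gamma_y$ depends only on the types in $B_3(y)$. Let $o_x=\max_{y\in B_5(x)}|\chi_y-\chi_x|$. For $z\in B_5(x)$ and every $y$,
\[
\bigl|(\chi_y-\chi_x)\one_{y\notin B_5(x)}-(\chi_y-\chi_z)\bigr|\le2o_x .
\]
By \eqref{eq:ward}, each of $I_z$ and the sum of the $|u_z|^2$ is then at most twice the other plus $8o_x^2\im G_{zz}$. The same holds with hats. By \eqref{eq:avg}, these additional terms have mean at most $Co_x^2$, whatever the types. Thus \eqref{eq:core}--\eqref{eq:plain} hold with $I_z,D_z^t$ in place of $|u_z|^2,d_z^t$, up to additive errors $C_Mo_x^2$. Also $\sum_xo_x^2\le C\|\nabla\chi\|^2$.

Let $e(\eta)=\E\mathcal E$. We have $d\mathcal E/d\eta=\sum_x\vartheta_x\,\partial\mathcal E/\partial\Gamma_x$, and the weights depend only on the types. Condition on the types and apply Lemma~\ref{le:onesite}, with $t=M$ at walls and $t=1$ elsewhere. Using \eqref{eq:weights} and then the three inequalities,
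\begin{align*}
-e'(\eta)&\le C\sum_x\Bigl(\E D_x^1+\alpha\,\E^xD_x^1+\beta\sum_{y\sim x}\E^xD_y^M\Bigr)\\
&\le C\sum_x\Bigl(\bigl(\Lambda^{-1/4}+\tfrac\beta M\bigr)\E I_x+\Lambda\,\E^xI_x+\alpha\sum_{y\sim x}\E^xI_y+M^4\gamma_x\E I_x\Bigr)+C_M\|\nabla\chi\|^2 .
\end{align*}
Each of the numbers $\Lambda^{-1/4}$, $\beta/M$, $\Lambda/\alpha$, $\alpha/\beta$ and $\eta M^4$ is at most $M^{-1/24}$. Multiply by $\eta$ and compare with $e(\eta)=\sum_x\E[(\gamma_x+\eta\vartheta_x)I_x]$, expanded by \eqref{eq:weights}. We obtain
\[
-\eta\,e'(\eta)\le CM^{-1/24}e(\eta)+C_M\,\eta\,\|\nabla\chi\|^2 .
\]
Now fix $M$ so that $CM^{-1/24}\le\theta$. Then $(\eta^\theta e)'\ge-C_M\|\nabla\chi\|^2$. Since $[\chi,G]=G[H,\chi]G$, \eqref{eq:ward} gives $e(\eta_0)\le C\eta_0^{-2}\|\nabla\chi\|^2$. Integrating from $\eta$ to $\eta_0$ yields $e(\eta)\le C_M\eta^{-\theta}\|\nabla\chi\|^2$.

It remains to return to a uniform absorption. We have $G_\eta=YG=GY^T$, where $Y=I-\ii\eta G_\eta\diag(\vartheta-1)$ has norm at most $\bar\vartheta$. Hence $[\chi,G_\eta]=Y[\chi,G]Y^T$. Since $\Gamma\ge\eta$, it follows that $\|[\chi,\eta G_\eta]\|_F^2\le\bar\vartheta^4\mathcal E$. This proves the proposition for $\eta\le\eta_0$. For larger $\eta$, use $\|[\chi,\eta G_\eta]\|_F\le\eta_0^{-1}\|[H,\chi]\|_F$. \qed

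\section{Rank of the transmission operators}\label{sec:rank}

A Frobenius bound alone gives only algebraic decay of singular values. To reach accuracy $\tau$ at a logarithmic cost, we iterate it over nested cutoffs, as is done with the Caccioppoli inequality in \cite{BH}. At the same time we lower the absorption to zero in a bounded number of steps.

\subsection{One layer}

\begin{lemma}\label{le:shell}
Let $\Sigma\subset\Omega$ have at most $V$ sites, and let $2\le\ell\le N$. Let $\xi:\Sigma\to\{1,\dots,\ell\}$ change by at most one along each edge. Let $A_\Sigma$ be the principal submatrix of $A$ on $\Sigma$, and let $T=\one_{\xi=1}A_\Sigma^{-1}\one_{\xi=\ell}$. If $N\ge C$, then with probability at least $1/2$,
\[
\rk_\tau T\le CV\ell^{-2+\varepsilon}\log^C(N/\tau).
\]
\end{lemma}

\begin{proof}
In this proof $G_b=(A_\Sigma-\ii b)^{-1}$. Set
\[
\nu=\lceil8/\varepsilon\rceil,\qquad \kappa=\ell^{2/\nu},\qquad m=\lceil\log_2(N^{12}/\tau)\rceil,\qquad w_i=(2m)^{i-\nu-1}(\ell-1).
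\]
Let $b_i=\kappa^{-i}$ for $0\le i\le\nu$, and let $b_{\nu+1}=0$. For real $s$ define
\[
T_i(s)=\one_{\xi\le s}\,G_{b_i}\,\one_{\xi\ge s+w_i},
\]
so that $T=T_{\nu+1}(1)$.

For a small $c$, conjugation by $e^{c\xi}$ changes $A_\Sigma-\ii$ by a matrix of norm at most $1/2$. This gives the Combes--Thomas bound $\|T_0(s)\|\le2e^{-cw_0}$ \cite{CT}. If this number exceeds $\tau_0:=2^{-m}$, then $\ell\le Cm^{\nu+2}$, and the lemma follows from $\rk_\tau T\le V$. Otherwise put
\[
\tau_{i+1}=2^{-m}\ell^2+4\kappa^2\tau_i\quad(i<\nu),\qquad r_i=\sup_s\E\,\rk_{\tau_i}T_i(s).
\]
Then $r_0=0$ and $\tau_\nu\le C\ell^62^{-m}$.

Fix $i\le\nu$ and $s$. For $1\le t\le m+1$ let $s_t=s+2(t-1)w_i$. Let $\chi_t$ equal one for $\xi\le s_t$, vanish for $\xi\ge s_t+w_i$, and be affine in $\xi$ in between. Take $f$ supported in $\{\xi\ge s+w_{i+1}\}$, and let $u=G_{b_{i+1}}f$. Then
\[
u=G_{b_i}f+Ru,\qquad R:=-\ii(b_i-b_{i+1})G_{b_i}.
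\]
For $t\le m$, the vector $g_t=f-\ii(b_i-b_{i+1})(1-\chi_{t+1})u$ depends linearly on $f$ and is supported in $\{\xi\ge s_t+2w_i\}$. Therefore
\begin{equation}\label{eq:step}
\chi_tu=\chi_tR\,\chi_{t+1}u+\chi_t\,T_i(s_t+w_i)\,g_t .
\end{equation}

\emph{The case $i<\nu$.} Since $\chi_t\chi_{t+1}=\chi_t$, equation \eqref{eq:step} can be written as
\[
(I-R)\chi_tu=[\chi_t,R]\,\chi_{t+1}u+\chi_t\,T_i(s_t+w_i)\,g_t .
\]
Here $\|R\|\le1-1/\kappa$, $\|g_t\|\le(1+\kappa)\|f\|$ and $\|u\|\le\ell^2\|f\|$. There is a subspace of vectors $f$, of codimension at most
\[
\sum_{t\le m}\Bigl(4\kappa^2\|[\chi_t,R]\|_F^2+\rk_{\tau_i}T_i(s_t+w_i)\Bigr),
\]
on which $\|\chi_tu\|\le\frac12\|\chi_{t+1}u\|+2\kappa^2\tau_i\|f\|$ for all $t\le m$. On this subspace, iteration gives $\|T_{i+1}(s)f\|\le\|\chi_1u\|\le\tau_{i+1}\|f\|$. Apply Proposition~\ref{pr:diff} with $\theta=\varepsilon/4$. Since $\|\nabla\chi_t\|^2\le CVw_0^{-2}$ and $\kappa^2b_i^{-\theta}\le\ell^\varepsilon$,
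\[
r_{i+1}\le m\bigl(C\ell^\varepsilon Vw_0^{-2}+r_i\bigr).
\]
Hence $r_\nu\le Cm^{3\nu+2}V\ell^{-2+\varepsilon}$.

\emph{The case $i=\nu$.} Now $b_\nu=\ell^{-2}$. By \eqref{eq:ward} and \eqref{eq:avg},
\[
\E\|R\|_F^2\le b_\nu\,\E\tr\im G_{b_\nu}\le CV\ell^{-2}.
\]
By Lemma~\ref{le:wegner}, $\|A_\Sigma^{-1}\|\le N^5$ with probability at least $3/4$. On this event we use \eqref{eq:step} directly. It gives $\|\chi_tu\|\le\frac12\|\chi_{t+1}u\|+2N^5\tau_\nu\|f\|$ for all $t\le m$, on a subspace of codimension at most
\[
Y=\sum_{t\le m}\Bigl(4\|R\|_F^2+\rk_{\tau_\nu}T_\nu(s_t+w_\nu)\Bigr).
\]
With $s=1$, we get on this subspace $\|Tf\|\le(2^{-m}+4\tau_\nu)N^5\|f\|\le\tau\|f\|$. Finally, $\E Y\le m(CV\ell^{-2}+r_\nu)$, and $Y\le4\E Y$ with probability at least $3/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:rank}}

Let $m=\lceil4\log_2N\rceil$ and $\ell=\lfloor L/m\rfloor$. If $\ell<2$, let $Z$ consist of the vectors that vanish on $X^L\setminus X$. Its codimension $V$ is then bounded by \eqref{eq:r}. For $u\in Z$ we have $u|_X=A_X^{-1}(Au)|_X$, and Lemma~\ref{le:wegner} concludes.

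Otherwise consider the $m$ disjoint layers
\[
\Sigma_i=\{y:(i-1)\ell<\dist(y,X)\le i\ell\},\qquad 1\le i\le m,
\]
with $\xi=\dist(\cdot,X)-(i-1)\ell$ on $\Sigma_i$. The matrices $A_{\Sigma_i}$ are independent. So, except with probability $N^{-4}$, the conclusion of Lemma~\ref{le:shell} holds for some $\Sigma=\Sigma_i$. By Lemma~\ref{le:wegner}, except with probability $CmN^{-4}$, all the matrices $A_{X^{i\ell}}$ have inverses of norm at most $N^5$.

Let $Y=X^{(i-1)\ell}$ and $D=Y\cup\Sigma\subset X^L$. Every vector $u$ satisfies
\[
u|_D=A_D^{-1}\bigl((Au)|_D+g\bigr),\qquad g=-\one_DH\one_{\Omega\setminus D}u .
\]
The vector $g$ is supported in $\{\xi=\ell\}$, and $\|g\|\le C\|u\|$. The resolvent identity gives
\[
A_D^{-1}g=A_\Sigma^{-1}g-A_D^{-1}\one_YH\,A_\Sigma^{-1}g .
\]
The first term vanishes on $X$. In the second, only the sites with $\xi=1$ are adjacent to $Y$. Hence
\[
\|u\|_X\le N^5\bigl(\|Au\|_{X^L}+C\|Tg\|\bigr).
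\]
On a subspace $Z$ of codimension at most $\rk_\tau T$ we have $\|Tg\|\le\tau\|g\|$, and \eqref{eq:local} follows. Since $\ell^{-2+\varepsilon}\le CL^{-2+\varepsilon}\log^2N$, the codimension is bounded by \eqref{eq:r}. \qed

\section{A multilevel double sweep}\label{sec:solver}

The algorithm sweeps through the scales, first from fine to coarse and then back. At each scale it solves overlapping local least squares problems. It passes to the next scale only those components that the local problems do not determine.

\subsection{Definition of the preconditioner}

Enlarging the grid if necessary, assume $n=2^J$. Put
\[
\Theta=N^6,\qquad \tau=\Theta^{-4J}.
\]
Let $\mathcal C_j$ be the partition of the grid into dyadic cubes of side $2^j$. We identify a cube with its set of sites. For $Q\in\mathcal C_j$, let $Q^*$ and $Q^{**}$ be the concentric cubes of three and five times the side, intersected with the grid.

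\smallskip
\noindent{\bf Setup.} We construct nested spaces $\mathcal V_j=\bigoplus_{Q\in\mathcal C_j}\mathcal V_Q$, where the vectors of $\mathcal V_Q$ are supported in $Q$. Each $\mathcal V_Q$ is given an orthonormal basis. Start with $\mathcal V_0=\mathbb C^\Omega$. For $j\ge1$ and $Q\in\mathcal C_j$, let $\mathcal W_Q$ consist of the vectors of $\mathcal V_{j-1}$ supported in $Q^{**}$. Let $\mathsf M_Q$ be the matrix of the form
\[
a_Q(w):=\|Aw\|_{Q^*}^2+\tau^2\|w\|^2,\qquad w\in\mathcal W_Q .
\]
Let $\mathsf K$ be the principal block of $\mathsf M_Q^{-1}$ for the basis vectors supported in $Q$.

Go through the indices of $\mathsf K$ in order. Accept an index if its diagonal entry, in the Schur complement with respect to the indices already accepted, exceeds $\Theta^4$. Let $S$ be the set of accepted indices. We define $\mathcal V_Q$ as the span of the vectors whose coordinates are the columns $\mathsf K_{\cdot S}$.

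\smallskip
\noindent{\bf Application.} Given $f$, let $u_0=0$. For $j=1,\dots,J$ and $Q\in\mathcal C_j$, let $c_Q\in\mathcal W_Q$ minimize
\[
\Phi_Q(c):=\|f-Au_{j-1}-Ac\|^2_{Q^*}+\tau^2\|c\|^2,
\]
and put $u_j=u_{j-1}+\sum_{Q\in\mathcal C_j}\one_Qc_Q$. The preconditioner is the linear map $Bf:=u_J$.

\subsection{Convergence}

\begin{proposition}\label{pr:error}
If $\|A\|\le\Theta$ and $\|A^{-1}\|\le\Theta$, then $\|I-BA\|\le\Theta^{-3}$.
\end{proposition}

\begin{proof}
The matrix $\mathsf K-\mathsf K_{\cdot S}\mathsf K_{SS}^{-1}\mathsf K_{S\cdot}$ is positive semidefinite, with diagonal entries at most $\Theta^4$. Its norm is thus at most $C_0N\Theta^4$. Let $\Pi$ be the projection orthogonal to the columns $\mathsf K_{\cdot S}$. Then $\|\Pi\one_Q\mathsf M_Q^{-1/2}\|^2=\|\Pi\mathsf K\Pi\|\le C_0N\Theta^4$, which means that
\begin{equation}\label{eq:approx}
\dist(\one_Qw,\mathcal V_Q)^2\le C_0N\Theta^4\,a_Q(w),\qquad w\in\mathcal W_Q .
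\end{equation}

Let $u=A^{-1}f$ and $e_j=u-u_j$. Define
\[
\epsilon_j=\Theta\dist(e_j,\mathcal V_j)+\tau\|e_j\|,
\]
so that $\epsilon_0=\tau\|u\|$. Let $p$ be the orthogonal projection of $e_{j-1}$ onto $\mathcal V_{j-1}$, and let $p_Q=\one_{Q^{**}}p\in\mathcal W_Q$. The rows of $A$ in $Q^*$ involve only sites of $Q^{**}$, so $\Phi_Q(p_Q)\le\epsilon_{j-1}^2$. Since $c_Q$ is the minimizer,
\[
a_Q(p_Q-c_Q)=\Phi_Q(p_Q)-\Phi_Q(c_Q)\le\epsilon_{j-1}^2 .
\]
Now $e_j=(e_{j-1}-p)+\sum_Q\one_Q(p_Q-c_Q)$, and there are at most $N$ cubes. By \eqref{eq:approx} and the inequality $\tau^2\|w\|^2\le a_Q(w)$,
\[
\epsilon_j\le\bigl(2+\sqrt N+\sqrt{C_0}\,N\Theta^3\bigr)\epsilon_{j-1}\le\Theta^4\epsilon_{j-1}.
\]
At the last level $Q=Q^*=\Omega$. Hence $\|Ae_J\|\le\Phi_Q(c_Q)^{1/2}\le\epsilon_{J-1}\le\Theta^{-4}\|u\|$, and $\|e_J\|\le\Theta^{-3}\|u\|$.
\end{proof}

\begin{proposition}\label{pr:dim}
Let $\varepsilon\in(0,1)$. With probability at least $1-CN^{-2}$, the hypotheses of Proposition~\ref{pr:error} hold, and
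\[
\dim\mathcal V_Q\le R_j:=C\,2^{j(d-2+\varepsilon)}\log^CN\qquad\text{for all $j$ and all }Q\in\mathcal C_j .
\]
\end{proposition}

\begin{proof}
The bounds on $A$ and $A^{-1}$ follow from (A2) and Lemma~\ref{le:wegner}. Apply Theorem~\ref{th:rank} to each of the at most $2N$ dyadic cubes, with $X=Q$ and $L=2^j$. Here $X^L\subset Q^*$ and $\log(1/\tau)\le C\log^2N$. We obtain $\|w\|_Q^2\le\Theta^2a_Q(w)$ on a subspace of $\mathcal W_Q$ of codimension $r\le C2^{j(d-2+\varepsilon)}\log^CN$.

The eigenvalues of $\mathsf K$ are the nonzero eigenvalues of the form $\|w\|_Q^2$ relative to $a_Q$. By the min-max principle, at most $r$ of them exceed $\Theta^2$, and none exceeds $\tau^{-2}$. If $|S|\ge r$, interlacing gives
\[
\Theta^{4|S|}\le\det\mathsf K_{SS}\le\tau^{-2r}\,\Theta^{2(|S|-r)} .
\]
Hence $|S|\le4Jr$.
\end{proof}

\subsection{Cost evaluation}

The bases are never formed on the fine grid. If $U_j$ denotes the basis matrix of $\mathcal V_j$, then $U_j=U_{j-1}E_j$ with $E_j$ block diagonal, and only $E_j$ is stored. For $P\in\mathcal C_j$ put
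\[
\mathsf G_P=U_j^*A^*\one_PAU_j,\qquad \mathsf r_P=U_j^*A^*\one_P(f-Au_j).
\]
These involve only the basis vectors of the at most $3^d$ cubes that form $P^*$. Write $u_j-u_{j-1}=U_{j-1}\mathsf y_j$ and $c_Q=U_{j-1}\mathsf c_Q$, so that $\mathsf y_j$ agrees with $\mathsf c_Q$ on the basis vectors in $Q$. For $Q\in\mathcal C_j$, and with sums over $P\in\mathcal C_{j-1}$, the algorithm reads as follows.
\begin{align*}
&\text{\bf setup:}&&\mathsf M_Q=\tau^2I+\sum_{P\subset Q^*}\mathsf G_P,\qquad \mathsf G_Q=E_j^*\Bigl(\sum_{P\subset Q}\mathsf G_P\Bigr)E_j;\\
&\text{\bf fine to coarse sweep:}&&\mathsf c_Q=\mathsf M_Q^{-1}\sum_{P\subset Q^*}\mathsf r_P,\qquad \mathsf r_Q=E_j^*\sum_{P\subset Q}(\mathsf r_P-\mathsf G_P\mathsf y_j);\\
&\text{\bf coarse to fine sweep:}&&Bf=\mathsf y_1+E_1\bigl(\mathsf y_2+E_2(\mathsf y_3+\cdots)\bigr).
\end{align*}

\begin{proof}[Proof of Theorem~\ref{th:solver}]
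Work on the event of Proposition~\ref{pr:dim} with $\varepsilon=1/20$. The error bound follows from Proposition~\ref{pr:error}. Level $j$ has $N2^{-jd}$ cubes. Each requires a bounded number of operations on matrices of order $O(R_j)$. The two sweeps therefore cost
\[
CN\sum_j2^{-jd}R_j^2\le CN\log^CN,
\]
since $2(d-2+\varepsilon)<d$.

The setup requires products, inverses of positive definite matrices, and Cholesky factorizations for orthonormalizing. By block recursion, all of these cost $O(R_j^\mu)$ with $\mu=\log_27$ \cite{Strassen}. The selection of $S$ has the same cost. One processes the first half of the indices recursively, forms the Schur complement on the second half with respect to the accepted indices, and processes the second half recursively. The setup thus costs $CN\sum_j2^{-jd}R_j^\mu$. This is at most $CN\log^CN$, because $\mu(d-2+1/20)<d$ for $d\le3$.
\end{proof}

With $\mu=3$ and $\varepsilon$ arbitrarily small, the last sum gives the cost stated after Theorem~\ref{th:solver} for classical linear algebra.

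\section{Sweeping preconditioners on strips}\label{sec:strips}

We return to the algorithms of \cite{BNT}, in dimension $d\ge2$. Fix a number $N_s$ of strips $\Omega_i=\{a_i\le x_1\le b_i\}$, with
\[
1=a_1<a_2<b_1<a_3<b_2<\dots<b_{N_s}=n .
\]
We assume that consecutive terms differ by at least a fixed fraction of $n$. In this section, constants may depend on that fraction and on $N_s$.

Let $\Pi_a$ be the projection onto the plane $x_1=a$. For a parameter $0\le\zeta\le C_0$, the discrete interface conditions are
\[
\mathcal B_{i,l}=-\ii\zeta\Pi_{a_i}-\Pi_{a_i}H\Pi_{a_i-1},\qquad
\mathcal B_{i,r}=-\ii\zeta\Pi_{b_i}-\Pi_{b_i}H\Pi_{b_i+1}.
\]
The local matrices are $A_i=A_{\Omega_i}-\ii\zeta(\Pi_{a_i}+\Pi_{b_i})$, with the terms at $a_1$ and $b_{N_s}$ omitted. Given interface data $h$, let $u_i=A_i^{-1}(h_{i,l}+h_{i,r})$ and
\[
(\mathscr Th)_{i+1,l}=\mathcal B_{i+1,l}u_i,\qquad(\mathscr Th)_{i-1,r}=\mathcal B_{i-1,r}u_i .
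\]
The substructured system has the matrix $I-\mathscr T$. Each of the six preconditioners in \cite[Table~1]{BNT} (Jacobi, GS, SGS, BJ, BGS and BSGS) is a product of at most three factors $(I-\mathscr N)^{\pm1}$. Each $\mathscr N$ consists of some of the blocks of $\mathscr T$, and is strictly block triangular in a suitable numbering.

\begin{theorem}\label{th:gmres}
Let $\varepsilon\in(0,1)$. With probability at least $1-CN^{-3}$, the following holds for each of these preconditioners and for every right-hand side. GMRES, applied to the left preconditioned substructured system, reduces the residual by the factor $1/N$ within $Cn^{d-2+\varepsilon}$ iterations.
\end{theorem}

\begin{proof}
Let $O_i=\Omega_i\cap\Omega_{i+1}$ and $A_i'=A_{O_i}-\ii\zeta(\Pi_{a_{i+1}}+\Pi_{b_i})$. By (A2) and Lemma~\ref{le:wegner}, we may assume that $A$, the $A_i$, the $A_i'$ and their inverses have norms at most $N^5$.

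We first bound $(I-\mathscr T)^{-1}$. Let $g=(I-\mathscr T)h$. On $O_i$ we have $A_i'u_i=\mathcal B_{i+1,l}u_i+h_{i,r}$ and $A_i'u_{i+1}=h_{i+1,l}+\mathcal B_{i,r}u_{i+1}$. Subtracting,
\[
A_i'(u_{i+1}-u_i)=g_{i+1,l}-g_{i,r}.
\]
So neighbouring fields differ by at most $2N^5\|g\|$ on their overlap. Glue the $u_i$ along the middle planes of the overlaps into one vector $u$. Then $\|Au\|\le CN^5\|g\|$. This bounds $u$, then each $u_i$, and then $h$, by $N^C\|g\|$.

Let $\mathscr M^{-1}$ be one of the preconditioners, and let $R=I-\mathscr M^{-1}(I-\mathscr T)$ be its error propagation operator. By nilpotency, $\mathscr M$ and $\mathscr M^{-1}$ are fixed polynomials in the blocks of $\mathscr T$. The operator $R$ is such a polynomial without constant term. Thus $\|R\|$ and $\|(I-R)^{-1}\|$ are at most $N^{C_1}$, for some $C_1\ge1$.

Each block of $\mathscr T$ evaluates $A_i^{-1}$ between planes at distance at least $cn$. Apply Theorem~\ref{th:rank} to $A_i$, with $\varepsilon/2$ in place of $\varepsilon$ and with $\tau$ a sufficiently small fixed power of $N$. Replacing each block by its low rank approximation shows that $R$ is within $N^{-4C_1}$ of a matrix of rank at most $r$, where $1\le r\le Cn^{d-2+\varepsilon}$.

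We conclude with Moret's inequality \cite{Moret}. It states that $m$ steps of GMRES for an invertible matrix $I-R$ reduce the residual at least by the factor
\[
\prod_{j\le m}s_j(R)\,s_j\bigl((I-R)^{-1}\bigr),
\]
where $s_j$ denotes the $j$th largest singular value. For $m=2r$ this factor is at most $N^{3rC_1}N^{-4rC_1}\le1/N$.
\end{proof}

\section{Conclusion}

Reflections slow the usual sweeps down, but random reflections also close most transmission channels. We have proved that this lowers the numerical rank of the transmission operators by almost a full power of the wavenumber, over any background medium. That gain is enough for a quasi-linear solver in two and three dimensions.

The results have three limitations. They concern the perturbed system, and they give no fast solver for the unperturbed one. They count exact arithmetic operations, and we have neither analyzed rounding errors nor run experiments. Finally, the proof relies on rare resonators of high contrast, so its constants are very large at weak noise. For the same reason it does not cover noise confined to a narrow interval. We expect Theorem~\ref{th:rank} to hold in that case too, with a constant governed by the mean free path. The analysis of \S~\ref{sec:solver} would then apply unchanged.

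\end{document}
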